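\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\CF{\mathcal F}
\def\CK{\mathcal K}

\begin{document}

\title[Counting in acylindrically hyperbolic groups]{Counting in acylindrically hyperbolic groups: directional growth, commutator subgroups and the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\bf Key words and phrases:} acylindrically hyperbolic group, directional growth, relative growth, central limit theorem, renewal.}

\begin{abstract}
We count the elements of length at most $n$ in the fibres of a homomorphism from an acylindrically hyperbolic group onto $\Z^d$, for an arbitrary finite symmetric generating set. The exponential rate of this count is a real-analytic, strictly concave function of the direction, and we determine the count itself up to a bounded factor. In particular, the commutator subgroup occupies a proportion of order $n^{-b_1/2}$ of the ball, where $b_1$ is the first Betti number. We also prove a central limit theorem on spheres, and an asymptotic formula for their size with an exponentially small error. No geodesic automaton is assumed.
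\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$, where $1\notin S$. Write $|g|$ for the word length, $\Sigma_n$ and $B_n$ for the sphere and the ball of radius $n$, and $\omega=\lim (\#B_n)^{1/n}$. Given a surjective homomorphism $\pi:G\to\Z^d$, put
$$
N_n(x)=\#\{g\in B_n:\ \pi(g)=x\}.
$$
This number vanishes unless $x/n$ lies in the convex hull $\Pi$ of $\pi(S)$. Our problem is to find its order of magnitude.

The model case is the free group of rank $d\geq2$, with its standard generators and its abelianization. There
$$
\sum_{g\in G}z^{|g|}e^{\langle t,\pi(g)\rangle}
=\frac{1-z^2}{1-2z(\cosh t_1+\dots+\cosh t_d)+(2d-1)z^2}.
$$
Rivin \cite{Ri} proved a central limit theorem for $\pi$ in this setting, and Sharp \cite{Sh} proved local limit theorems. Pollicott and Sharp \cite{PS} studied the growth of the commutator subgroup of a surface group. For non-elementary hyperbolic groups, the central limit theorem is due to Calegari and Fujiwara \cite{CF}, and Cantrell and Sharp \cite{CS} obtained asymptotics of the form $\omega^nn^{-d/2}$ for the kernel of $\pi$.

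The results for hyperbolic groups rest on Cannon's finite automaton of geodesics \cite{Ca}. Gekhtman, Taylor and Tiozzo \cite{GTT} proved central limit theorems for many more groups, but again for generating sets which admit such an automaton. Whether these counting laws hold for every generating set, outside the class of hyperbolic groups, has to our knowledge remained open.

We show that they hold for all \emph{acylindrically hyperbolic} groups, in the sense of Osin \cite{Os}. This class contains the non-elementary relatively hyperbolic groups, the mapping class groups of closed surfaces of genus at least two, $\mathrm{Out}(F_k)$ for $k\geq2$, and the non-cyclic, directly indecomposable right-angled Artin groups. It contains groups with unsolvable word problem, so an automaton need not exist.

The earlier results known to us in this generality are coarser. Schesler \cite{Sc} proved that the exponential growth rate of a subgroup containing a generalized loxodromic element exists. The bound $\#B_n\asymp\omega^n$ is known from the work of Fujiwara and Sela (see \cite{FS,Fu}). Choi \cite{Ch} proved that Morse elements are generic in balls.

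Throughout the paper, \emph{$G$ is finitely generated and acylindrically hyperbolic, and $S$ is arbitrary}. We write $a\asymp b$ when $a/b$ stays between two positive constants.

\subsection{The directional growth function}
The first question is ``{\em how does the count depend on the direction $x/n$}?''

\begin{theorem}\label{thm-direction}
Let $d\geq1$. There is a real-analytic function $\gamma$ on the interior of $\Pi$, with negative definite Hessian and with $\gamma(0)=\log\omega$, which has the following property. For every compact subset $\Omega$ of the interior of $\Pi$,
$$
N_n(x)\asymp n^{-d/2}e^{n\gamma(x/n)}
$$
uniformly for large $n$ and $x\in n\Omega\cap\Z^d$.
\end{theorem}

Some hypothesis on $G$ is needed. Marashdeh \cite{Ma} computed the exponential rate of $N_n(x)$ for lamplighter groups, and there it is neither analytic nor strictly concave.

\subsection{Growth of the commutator subgroup}
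The direction $x=0$ gives the following.

\begin{theorem}\label{thm-kernel}
Let $H$ be a normal subgroup of $G$ such that $G/H$ is abelian of torsion-free rank $d\geq1$. Then
$$
\#(H\cap B_n)\asymp \omega^n n^{-d/2},
$$
and the series $\sum_{g\in H}z^{|g|}$ is not a rational function.
\end{theorem}

\subsection{Spheres and the central limit theorem}
Part (i) below does not involve $\pi$. So it also applies to groups with finite abelianization, such as the mapping class groups above.

\begin{theorem}\label{thm-sphere}
{\rm (i)} There are a periodic sequence $c_n\geq1$ and a number $0<\theta<\omega$ such that
$$
\#\Sigma_n=c_n\omega^n+O(\theta^n).
$$

{\rm (ii)} Let $d\geq1$ and let $g_n$ be uniformly distributed on $\Sigma_n$. Then $\pi(g_n)/\sqrt n$ converges in law to a centred Gaussian vector with positive definite covariance.
\end{theorem}

\subsection{The method and its sources}
We give the element $g$ the weight $e^{\langle t,\pi(g)\rangle}$. Section 2 shows that weighted spheres have purely exponential growth. Section 3 shows that, apart from an exponentially small proportion, their elements move linearly far in a hyperbolic space. In Section 4 we cut shortest words at points across which only finitely much information passes. This gives a renewal equation, whose leading poles are identified in Section 5. The theorems are deduced in Section 6.

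Several devices are borrowed. Joining two elements by one of finitely many loxodromic elements is standard, see \cite{Ya,FS}. The differential inequality in Proposition \ref{pro-pure} has the form of that of Aizenman and Newman \cite{AN}, and its combination with submultiplicativity follows Hutchcroft \cite{Hu}. Lemma \ref{lem-track} is related to the arguments of Mathieu and Sisto \cite{MS} for random walks. Our cut points are modelled on the cone points of Ornstein--Zernike theory \cite{CIV}. Word differences come from \cite{Ep}, and the insertion argument in Section 5 is in the spirit of Kesten's pattern theorem \cite{Ke}.

\section{\textbf{Purely exponential growth}}

By hypothesis, $G$ has a non-elementary isometric action on a geodesic hyperbolic space $X$ which is \emph{acylindrical}. This means that for every $\kappa$ there are $R$ and $M$ such that, whenever $d_X(x,y)\geq R$, at most $M$ elements of $G$ move both $x$ and $y$ by at most $\kappa$. We use two facts from \cite[Theorem 1.1 and Corollary 1.5]{Os}.
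\begin{itemize}
\item[(O1)] $G$ has infinitely many loxodromic elements whose pairs of fixed points at infinity are pairwise disjoint. In particular, $G$ contains a free group of rank two.
\item[(O2)] If $H$ is a subgroup and $H\cap gHg^{-1}$ is infinite for all $g\in G$, then $H$ is acylindrically hyperbolic.
\end{itemize}

Fix $o\in X$ and put $\|g\|=d_X(o,go)$. We rescale $X$ so that $\|g\|\leq|g|$. The Gromov product is
$$
(x|y)_p=\tfrac12\big(d_X(p,x)+d_X(p,y)-d_X(x,y)\big),\qquad (x|y)=(x|y)_o.
$$
It is $1$-Lipschitz in each of the three points. Fix $\delta\geq1$ such that
\begin{equation}\label{hyp}
(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta,
\end{equation}
and such that the points of geodesics $[p,x]$ and $[p,y]$ at a common distance $s\leq(x|y)_p$ from $p$ are at most $\delta$ apart. Then $d_X(p,[x,y])\leq(x|y)_p+\delta$. Note also that
\begin{equation}\label{product}
\|ab\|=\|a\|+\|b\|-2(a^{-1}o|bo).
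\end{equation}

\begin{lemma}\label{lem-occur}
For every $\kappa$ there are $R$ and $M$ with the following property. Let $d_X(x,y)\geq R$, let $\sigma$ be a geodesic segment and let $\sigma'$ be a subsegment of length $T$. Then at most $M(T+1)$ elements $g$ satisfy $d_X(gx,\sigma')\leq\kappa$ and $d_X(gy,\sigma)\leq\kappa$.
\end{lemma}

\begin{proof}
Let $gx$ and $gy$ be within $\kappa$ of $\sigma(s)\in\sigma'$ and $\sigma(s')$ respectively. Then $|s'-s|$ differs from $d_X(x,y)$ by at most $2\kappa$. Classify $g$ by $\lfloor s\rfloor$ and the sign of $s'-s$. If $g$ and $g'$ are in the same class, then $g^{-1}g'$ moves $x$ and $y$ by at most $6\kappa+1$. Now apply acylindricity.
\end{proof}

\begin{lemma}\label{lem-join}
There are a set $\CF\subset G$ of three elements and constants $\kappa_0,C$ with the following properties.

{\rm (i)} For all $a,b\in G$ there is $f\in\CF$ with $(a^{-1}o|fo)\leq\kappa_0$ and $(f^{-1}o|bo)\leq\kappa_0$. We fix such an $f$ and put $a*b=afb$.

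{\rm (ii)} If $f\in\CF$ and both of these products are at most $\kappa_0+\delta$, then $\|afb\|\geq\|a\|+\|b\|$.

{\rm (iii)} For each $g$, at most $C(\|g\|+1)$ pairs $(a,b)$ satisfy $a*b=g$.
\end{lemma}

\begin{proof}
Take $f_1,f_2,f_3$ as in (O1). There is $\kappa_0$ such that $(f_i^no|f_j^no)\leq\kappa_0-\delta$ for $i\neq j$ and all $n\in\Z$. Put $\kappa=\kappa_0+3\delta$ and $\CF=\{f_1^n,f_2^n,f_3^n\}$. Here $n$ is so large that, for $f\in\CF$, the number $\|f\|$ exceeds both $4\kappa$ and the constant $R$ of Lemma \ref{lem-occur}. By \eqref{hyp}, each of the two conditions in (i) fails for at most one $f$. This proves (i).

Under the hypothesis of (ii), put $x_1=ao$, $x_2=afo$ and $x_3=afbo$. Then
$$
(o|x_2)_{x_1}\leq\kappa_0+\delta,\qquad (x_2|x_3)_{x_1}\geq\|f\|-\kappa_0-\delta.
$$
Hence $(o|x_3)_{x_1}\leq\kappa_0+2\delta$ by \eqref{hyp}. Two applications of \eqref{product} now give (ii). Moreover $x_1$, and by symmetry $x_2$, lie within $\kappa$ of $[o,x_3]$. So (iii) follows from Lemma \ref{lem-occur} with $x=o$ and $y=fo$.
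\end{proof}

Order the set $S$. The \emph{normal word} of $g$ is the lexicographically first of its shortest words. Every factor of a normal word is normal. We identify elements with their normal words, and we write $\|y\|$ and $\pi(y)$ for the values at the element represented by a word $y$.

Fix $t\in\R^d$; constants may depend on it. Put $\chi(g)=e^{\langle t,\pi(g)\rangle}$, and define the weight of a set by summation. The numbers
$$
Z_n(t)=\sum_{g\in\Sigma_n}e^{\langle t,\pi(g)\rangle}
$$
are submultiplicative. So the \emph{pressure} $P(t)=\lim\frac1n\log Z_n(t)$ exists, and $Z_n(t)\geq\lambda^n$, where $\lambda=e^{P(t)}$. The function $P$ is convex, even and Lipschitz. In particular $\lambda\geq\omega>1$.

\begin{pro}\label{pro-pure}
There is $C_0\geq1$ such that $\chi(B_n)\leq C_0\lambda^n$ for all $n$.
\end{pro}

\begin{proof}
Let $Z(z)=\sum_nZ_n(t)z^n$. For $1/(2\lambda)\leq z<1/\lambda$, Lemma \ref{lem-join} (iii) gives
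$$
Z(z)^2\leq C\sum_{g}(|g|+1)\chi(g)z^{|g|}\leq C'Z'(z).
$$
Integrating $(-1/Z)'\geq1/C'$ from $z$ to $1/\lambda$, we get $Z(z)\leq C'/(\lambda^{-1}-z)$. The choice $z=\frac{n}{(n+1)\lambda}$ shows that the numbers $a_j=Z_j(t)\lambda^{-j}$ satisfy $a_0+\dots+a_n\leq C''(n+1)$. Hence $a_j+a_{n-j}\leq2C''$ for some $j$, and $a_n\leq a_ja_{n-j}\leq(C'')^2$. As $\lambda>1$, the bound passes from spheres to balls.
\end{proof}

We shall use the normalized weight
$$
\mu(g)=\chi(g)\lambda^{-|g|},\qquad\text{so that}\qquad 1\leq\mu(\Sigma_n)\leq C_0.
$$
When a normal word is cut into factors, its weight is the product of their weights.

\section{\textbf{Linear progress}}

We first show that spheres do not concentrate in any one direction of $X$.

\begin{lemma}\label{lem-shadow}
For every $\varepsilon>0$ there is $K$ such that, for all $x\in X$ and all $n$,
$$
\mu\{g\in\Sigma_n:\ (x|go)>K\}\leq\varepsilon.
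$$
\end{lemma}

\begin{proof}
Otherwise there are points $x_i$ and sets $A_i\subset\Sigma_{n_i}$ with $\mu(A_i)>\varepsilon$ and $(x_i|go)>i$ for all $g\in A_i$. In particular $n_i>i$ and $d_X(o,x_i)>i$. Pass to a subsequence such that, for each $h\in G$, the sequence $(hx_i|x_i)$ either is bounded or tends to infinity. By \eqref{hyp}, the elements $h$ of the second kind form a subgroup $H$.

\emph{Step 1: $\#(H\cap B_j)\leq C(j+1)$.} Take $R$ from Lemma \ref{lem-occur} with $\kappa=3\delta$. Put $T=j+3\delta$ and $\sigma=[o,x_i]$, with $i$ large. Let $h\in H\cap B_j$, $s\in\{T,T+R\}$ and $z=h\sigma(s)$. Since $(z|hx_i)_{ho}=s$ and $(hx_i|x_i)_{ho}\geq s$, we have $(z|x_i)_{ho}\geq s-\delta$. Equivalently, $(ho|x_i)_z\leq\delta$. Also $(o|ho)_z\geq s-j>2\delta$, so that $(o|x_i)_z\leq2\delta$ by \eqref{hyp}. Thus $z$ is within $3\delta$ of $\sigma$. Since $|d_X(o,z)-s|\leq j$, Lemma \ref{lem-occur} applies with $\sigma'=\sigma([0,2T])$ and gives the claim.

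\emph{Step 2: if $h_1,\dots,h_k$ lie in distinct left cosets of $H$, then $\sum_l\mu(h_l)\leq C_0^2/\varepsilon$.} Let $J=\max|h_l|$, and let $A_{i,l}$ be the set of prefixes of length $n_i-|h_l|$ of the words in $A_i$. Then $\mu(A_{i,l})\geq\varepsilon/C_0$, and every $g\in h_lA_{i,l}$ satisfies $(h_lx_i|go)\geq i-2J$. For $l\neq l'$ the sequence $(h_lx_i|h_{l'}x_i)$ is bounded. So for large $i$ the sets $h_lA_{i,l}\subset B_{n_i}$ are pairwise disjoint. Since $\chi(h_lA_{i,l})\geq\mu(h_l)\lambda^{n_i}\varepsilon/C_0$, the claim follows from Proposition \ref{pro-pure}.

\emph{Step 3.} By Step 1, each left coset of $H$ has $O(J)$ elements in $B_J$, uniformly in the coset. By Step 2, the suprema of $\mu$ on the cosets are summable. So for every $\eta>0$ there is a finite union $U$ of left cosets with
$$
\mu(B_J\setminus U)\leq\eta J\qquad\text{for all }J\geq1.
$$
By Step 1, $H$ contains no free group of rank two. By (O1) and (O2) there is $b\in G$ such that $H\cap bHb^{-1}$ is finite. Then $U\cap Ub^{-1}$ is finite, and any other element $g$ satisfies $g\notin U$ or $gb\notin U$. Since $\mu(g)\leq C_b\mu(gb)$, we get
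$$
J\leq\mu(B_J)\leq\mu(U\cap Ub^{-1})+\eta J+C_b\eta(J+|b|).
$$
This is false for small $\eta$ and large $J$.
\end{proof}

\begin{lemma}\label{lem-weak}
For every $\varepsilon>0$ there is $c>0$ such that $\mu\{g\in\Sigma_n:\|g\|\leq cn\}\leq\varepsilon$ for all large $n$.
\end{lemma}

\begin{proof}
Call this set $E$, and take $K$ from Lemma \ref{lem-shadow} for $\varepsilon/(2C_0)$. Cut each $g\in E$ in all $n+1$ ways as $g=ab$. For each length of $a$, the words with $(a^{-1}o|bo)>K$ have weight at most $\varepsilon/2$. The other pairs satisfy $\|a*b\|\leq cn+2K+O(1)$ by \eqref{product}, and $|a*b|\leq n+O(1)$. Lemma \ref{lem-join} (iii) and Proposition \ref{pro-pure} yield
$$
(n+1)\big(\mu(E)-\varepsilon/2\big)\leq C(cn+K+1),
$$
where $C$ is independent of $c$, $K$ and $n$. Take $c=\varepsilon/(4C)$.
\end{proof}

\begin{pro}\label{pro-progress}
There are $c\in(0,\frac12)$, $\alpha\in(0,1)$ and $C$ such that, for all $n$,
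$$
\mu\{g\in\Sigma_n:\ \|g\|<2cn\}\leq C\alpha^n.
$$
\end{pro}

\begin{proof}
We choose four constants in turn. Take $c_1$ from Lemma \ref{lem-weak} for $\varepsilon=1/16$. Take $\Lambda$ with $C_0e^{-\Lambda c_1/2}\leq1/8$. Take $K$ from Lemma \ref{lem-shadow} for $\varepsilon=e^{-\Lambda}/8$. Finally take $m$ so large that Lemma \ref{lem-weak} applies to $\Sigma_m$, $4K\leq c_1m$ and $e^{2K\Lambda/m}\leq2$. Put $\beta=\Lambda/m$. Then for every $a\in G$,
$$
\sum_{b\in\Sigma_m}\mu(b)e^{-\beta(\|ab\|-\|a\|)}\leq\frac12.
$$
Indeed, the terms with $(a^{-1}o|bo)>K$ contribute at most $1/8$, because $\|ab\|-\|a\|\geq-m$. By \eqref{product}, the other terms with $\|b\|\leq c_1m$ contribute at most $2/16$, and the rest at most $1/8$.

Cutting normal words into factors of length $m$, we obtain
$$
\sum_{g\in\Sigma_n}\mu(g)e^{-\beta\|g\|}\leq 2C_0\,2^{-n/m}.
$$
The proposition follows for any $c<1/2$ with $2c\Lambda<\log2$.
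\end{proof}

\section{\textbf{Regeneration points}}

A \emph{path} is a sequence $u=(u_0,\dots,u_n)$ in $G$ with $d_S(u_i,u_{i+1})\leq1$, where $d_S$ is the word metric. It is \emph{$A$-geodesic} if $d_S(u_0,u_n)\geq n-A$; its subpaths then have the same property. It is \emph{$c$-fast} if $\|u_0^{-1}u_n\|\geq cn$.

\begin{lemma}\label{lem-track}
For all $c>0$ and $A\geq0$ there is $r$ with the following property. Let $u,v$ be paths with the same endpoints, where $v$ is $A$-geodesic. Suppose that every subpath of $u$ which contains the index $i$ and has length at least $\ell$ is $c$-fast. Then $d_S(u_i,v)\leq\ell+r$. If $u$ is also $A$-geodesic and $v_i$ is defined, then $d_S(u_i,v_i)\leq2(\ell+r)+A$.
\end{lemma}

\begin{proof}
Put $\Delta=\delta+2$, $\Lambda=27\Delta/c$ and $\kappa=\Lambda+2\delta+1$. Let $R$ be the acylindricity constant for $4\kappa$, and choose an integer $l$ with $l\Delta\geq R+2\kappa$. Consider the elements $h$ for which there are $a,b\in G$ with
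\begin{equation}\label{finite}
|a|,|b|\leq l\Lambda,\qquad\|b\|\geq R,\qquad\|h\|\leq2\kappa,\qquad d_X(ao,hbo)\leq2\kappa.
\end{equation}
If $h,h'$ correspond to the same $a,b$, then $h^{-1}h'$ moves $o$ and $bo$ by at most $4\kappa$. So these elements form a finite set, contained in some ball $B_{r_0}$.

Let $i^-\leq i\leq i^+$ be the indices nearest to $i$ at which $u$ is within $r_0$ of $v$, and let $n=i^+-i^-$. It suffices to reach a contradiction when $n\geq\ell$ and $n$ is large in terms of $c$ and $A$. Let $v'$ be the subpath of $v$, possibly reversed, which joins points within $r_0$ of $u_{i^-}$ and $u_{i^+}$. Its length is at most $n+2r_0+A\leq2n$.

Let $\sigma$ be a geodesic from $p=u_{i^-}o$ to $p'=u_{i^+}o$. It has length $T\geq cn$. Put $\varphi(x)=(x|p')_p$. If $\varphi(y)>\varphi(x)+\delta$, then $(x|y)_p\leq\varphi(x)+\delta$ by \eqref{hyp}, and hence
\begin{equation}\label{projection}
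d_X\big(x,\sigma(\varphi(x))\big)\leq d_X(p,x)-\varphi(x)+\delta\leq d_X(x,y)+2\delta.
\end{equation}
For integers $k$ with $T/4\leq k\Delta\leq3T/4$, let $i_k$ be the first index after $i^-$ with $\varphi(u_{i_k}o)\geq k\Delta$. Define $j_k$ in the same way for $v'$. Both values of $\varphi$ are less than $k\Delta+1$, and $i^-<i_k<i^+$. The numbers
$$
e_k=(i_{k+1}-i_k)+(j_{k+1}-j_k)
$$
have sum at most $3n$. By \eqref{projection}, $u_{i_k}o$ and $v'_{j_k}o$ are within $e_k+2\delta+1$ of $\sigma(k\Delta)$. Averaging over at least $T/(3\Delta)$ values of $k$, we find one with
$$
e_k+e_{k+l}+\frac1l(e_k+\dots+e_{k+l-1})\leq\frac{27n\Delta}{T}\leq\Lambda.
$$
Then \eqref{finite} holds with $h=u_{i_k}^{-1}v'_{j_k}$, $a=u_{i_k}^{-1}u_{i_{k+l}}$ and $b=(v'_{j_k})^{-1}v'_{j_{k+l}}$. So $u_{i_k}$ is within $r_0$ of $v$, contrary to the choice of $i^\pm$.

Finally, if both paths are $A$-geodesic, comparison of distances from the initial point gives $|i-j|\leq d_S(u_i,v_j)+A$. The last assertion follows.
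\end{proof}

From now on, $c$ and $\alpha$ are the constants of Proposition \ref{pro-progress}. Put $h_0=\lceil\delta/c\rceil$.

\begin{lemma}\label{lem-stable}
Let $z_L,\dots,z_n\in X$ satisfy $d_X(z_s,z_{s+1})\leq1$ and $d_X(o,z_s)\geq cs$. Then $(z_s|z_n)\geq cs-h_0-\delta$ for $L\leq s\leq n$.
\end{lemma}

\begin{proof}
We have $(z_s|z_{s'})\geq cs-h_0$ when $0\leq s'-s\leq h_0$. This settles the case $s\geq n-h_0$. For smaller $s$, use descending induction and apply \eqref{hyp} to $z_s,z_{s+h_0},z_n$.
\end{proof}

Let $K$ and the integer $m$ be constants, to be fixed in Lemma \ref{lem-tail}. With $b_0=2K+4\delta$, we require
\begin{equation}\label{large-m}
cm>b_0+h_0+\delta.
\end{equation}
For a word $y=y_1\dots y_n$ over $S$, normal or not, write $y[i,j]=y_{i+1}\dots y_j$. A multiple $i$ of $m$ with $m\leq i\leq n-m$ is a \emph{regeneration point} of $y$ if
\begin{itemize}
\item[(R1)] every factor $y'$ of length $s\geq m$ which begins or ends at position $i$ satisfies $\|y'\|\geq cs+b_0$;
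\item[(R2)] $\big(y[i-m,i]^{-1}o\,\big|\,y[i,i+m]o\big)\leq K$.
\end{itemize}

Let $i$ be such a point, and let $j\leq i-m$ and $j'\geq i+m$. Apply Lemma \ref{lem-stable} on both sides of $i$. Together with (R2), \eqref{large-m} and two uses of \eqref{hyp}, it gives $(y[j,i]^{-1}o|y[i,j']o)\leq K+2\delta$. Therefore
\begin{equation}\label{across}
\|y[j,j']\|\geq\|y[j,i]\|+\|y[i,j']\|-b_0\geq c(j'-j)+b_0.
\end{equation}
This has two consequences.

First, every factor of length at least $4m/c$ which contains position $i$ is $(c/2)$-fast. If one of its two sides is shorter than $m$, this follows from (R1) and the triangle inequality.

Second, regeneration is local. A position $i$ is a regeneration point of $y$ if and only if it is one for both $y[0,i+m]$ and $y[i-m,n]$. In that case, by \eqref{across}, \emph{the regeneration points of $y$ are exactly those of these two factors}, positions being counted in $y$.

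\begin{lemma}\label{lem-tail}
One can choose $K$ and $m$ so that, for every $j$, the normal words of length $n$ with at most $j$ regeneration points have $\mu$-weight at most $C_j2^{-n/m}$.
\end{lemma}

\begin{proof}
Put $\eta=(6C_0)^{-4}$. Cut a word at the multiples of $m$ into $k=\lceil n/m\rceil$ blocks. Call an interval of $l$ consecutive blocks \emph{bad} in either of the following cases:
\begin{itemize}
\item it has a prefix or suffix $y'$ of length $s\geq\max\{m,(l-1)m\}$ with $\|y'\|<2cs$;
\item it consists of two full blocks which violate (R2).
\end{itemize}
Choose $K$ by Lemma \ref{lem-shadow} so that the second case has weight at most $\eta^2/2$. By Proposition \ref{pro-progress}, the first case has weight at most $C\alpha^{lm/2}$, with $C$ independent of $m$. So we can choose $m$, subject to \eqref{large-m}, such that the bad normal words on any given interval of $l$ blocks have weight at most $\eta^l$.

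Suppose a normal word has at most $j$ regeneration points. At least $k-2-j$ multiples of $m$ fail (R1) or (R2). Each is an endpoint of a block in a bad interval, since $cs+b_0\leq2cs$ for $s\geq m$. So bad intervals cover at least $(k-2-j)/2$ blocks. A minimal subcover is a union of two families of disjoint intervals, and one of them covers at least $(k-2-j)/4$ blocks. There are at most $3^k$ families of disjoint intervals, and each remaining block has weight at most $C_0$. The total weight is thus at most
$$
(3C_0)^k\eta^{(k-2-j)/4}=(6C_0)^{j+2}\,2^{-k}.\qedhere
$$
\end{proof}

We next show that normality can be checked with a finite memory at the regeneration points. Let $\bar S=S\cup\{1\}$, with $1$ as the least letter. A word $y\in S^n$ fails to be normal exactly when a lexicographically smaller word $y'\in\bar S^n$ represents the same element.

\begin{lemma}\label{lem-rival}
There is a ball $D\subset G$ such that, for every non-normal word $y$, the word $y'$ can be chosen with $y[0,i]^{-1}y'[0,i]\in D$ at every regeneration point $i$ of $y$.
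\end{lemma}

\begin{proof}
Take a shortest non-normal factor $z$ of $y$. Replace it by a smaller word $z'$ over $\bar S$ with the same length and value. Outside $z$ the differences $y[0,i]^{-1}y'[0,i]$ are trivial. Proper factors of $z$ are normal, so $z$ and $z'$ trace $2$-geodesic paths. At a regeneration point of $y$ inside $z$, apply Lemma \ref{lem-track} with $c/2$ in place of $c$ and $\ell=4m/c$.
\end{proof}

\section{\textbf{Analyticity of the pressure}}

We keep $t$ fixed, together with the constants built from it. The letter $\tau$ denotes a parameter in $\C^d$ close to $t$. The \emph{series} of a family of words is the sum of $z^{n}e^{\langle\tau,\pi(y)\rangle}$ over its members $y$, where $n$ is the length of $y$. The series of all normal words is $Z(z,\tau)=\sum_nZ_n(\tau)z^n$.

Call a series \emph{regular} if it converges absolutely and uniformly for $|z|\leq(1+\varepsilon)/\lambda$ and $|\tau-t|\leq\varepsilon$, for some $\varepsilon>0$. By Lemma \ref{lem-tail}, the normal words with at most $j$ regeneration points have a regular series, with $\varepsilon$ independent of $j$.

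\subsection{A renewal equation}
A word $y$ of length $n$ with regeneration points $i_1<\dots<i_k$, where $k\geq1$, is covered by the \emph{pieces}
$$
y[0,i_1+m],\qquad y[i_l-m,i_{l+1}+m]\quad(1\leq l<k),\qquad y[i_k-m,n].
$$
We call them initial, middle and final pieces. Their \emph{labels} are $y[0,i_1]$, $y[i_l,i_{l+1}]$ and $y[i_k,n]$. Consecutive pieces overlap in a \emph{window} of $2m$ letters. By locality, each piece has only the one or two indicated regeneration points. Conversely, gluing such pieces along equal windows produces a word whose regeneration points are exactly the centres of the windows.

For $E\subset D$ and a word $u$, let $\Phi_u(E)$ consist of the elements of $D$ which have one of the forms
$$
u^{-1}hu'\quad(h\in E),\qquad\qquad u^{-1}u'\quad(u'<u).
$$
Here $u'$ is a word over $\bar S$ of the same length as $u$. Start from the empty set and apply $\Phi_u$ for the successive labels $u$ of $y$. At each stage we obtain the differences with those strictly smaller words whose differences have so far belonged to $D$ at each cut. By Lemma \ref{lem-rival}, $y$ is normal if and only if the last set does not contain $1$.

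Form a directed graph whose states are the pairs (window, subset of $D$).
\begin{itemize}
\item A normal middle piece with label $u$ gives, for each $E$, an edge from (its first window, $E$) to (its last window, $\Phi_u(E)$).
\item A normal initial piece with label $u$ gives an entrance to (its window, $\Phi_u(\emptyset)$).
\item A normal final piece with label $u$ gives an exit from (its window, $E$) whenever $1\notin\Phi_u(E)$.
\end{itemize}
Concatenation of labels is a bijection from the walks that run from an entrance to an exit onto the normal words that have a regeneration point. Delete the states which lie on no such walk. There are finitely many states, and the series of the entrances, edges and exits are regular.

For a state $q$, let $\CK_q$ be the set of labels of closed walks at $q$. They are normal words, their lengths are multiples of $m$, and distinct closed walks at $q$ have distinct labels. The series of $\CK_q$ is $1/(1-F_q)$, where $F_q$ is the series of first returns to $q$.

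\begin{lemma}\label{lem-renewal}
There is a non-empty set $\Theta$ of states such that
$$
Z=V+\sum_{q\in\Theta}\frac{W_q}{1-F_q},
$$
where $V,W_q,F_q$ are regular and $F_q(1/\lambda,t)=1$.
\end{lemma}

\begin{proof}
Consider the non-negative matrix of the series of edges, evaluated at $(1/\lambda,t)$. Its spectral radius is $1$, because $Z(z,t)$ converges for $0<z<1/\lambda$ and diverges at $1/\lambda$. Let $\Theta$ contain one state from each irreducible block of spectral radius $1$. By the Perron--Frobenius theorem, deleting $\Theta$ leaves a matrix of spectral radius less than $1$, and $F_q(1/\lambda,t)=1$ for $q\in\Theta$. So the series of walks with no intermediate state in $\Theta$ are regular.

No walk joins two different states of $\Theta$. Otherwise $Z(z,t)$ would be at least a constant multiple of $(1-\lambda z)^{-2}$ as $z\uparrow1/\lambda$, contrary to Proposition \ref{pro-pure}. The formula follows by cutting walks at their visits to $\Theta$.
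\end{proof}

Let $q\in\Theta$, and let $p_q$ be the greatest common divisor of the lengths in $\CK_q$. Then $F_q$ is a series in $z^{p_q}$. The zeros of $1-F_q(z,t)$ in $|z|\leq1/\lambda$ are simple, and they are the points $\zeta/\lambda$ with $\zeta^{p_q}=1$. Decrease $\varepsilon$, and then the neighbourhood of $t$. The zeros of $1-F_q(z,\tau)$ in $|z|\leq(1+\varepsilon)/\lambda$ are then the simple zeros $\zeta e^{-P_q(\tau)}$, where $P_q$ is holomorphic, real for real $\tau$, and $P_q(t)=P(t)$. By the residue theorem,
\begin{equation}\label{branches}
Z_n(\tau)=\sum_{q\in\Theta}c_{q,n}(\tau)e^{nP_q(\tau)}+O\big(\lambda^n(1+\varepsilon)^{-n}\big),
\end{equation}
where $c_{q,n}$ is holomorphic in $\tau$ and periodic in $n$. In the same way, $\mu(\CK_q\cap\Sigma_n)$ has a positive limit along the multiples of $p_q$.

\subsection{All branches coincide}
The set $\Theta$ may have several elements. We show that each of its components alone imitates most of the elements of $G$.

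\begin{pro}\label{pro-equal}
For every $q\in\Theta$ and every real $\tau$ close to $t$, we have $P_q(\tau)=P(\tau)$.
\end{pro}

\begin{proof}
Since $\CK_q$ consists of normal words, $P_q(\tau)\leq P(\tau)$. We prove the converse in four steps. Let $\mu'$ be the normalized weight attached to $\tau$. Proposition \ref{pro-pure} holds at $\tau$. Since $P$ is Lipschitz, Proposition \ref{pro-progress} holds for $\mu'$ with the same $c$, if $\tau$ is close enough to $t$.

\emph{Step 1: tempered words.} Call a normal word \emph{tempered} if each factor $y$ of length $l\geq cs/4+L$ satisfies $\|y\|\geq2cl$, where $s$ is the distance from the factor to the nearer end of the word. For both $\mu$ and $\mu'$, the other normal words of a given length have weight at most
$$
C\sum_{s\geq0}\ \sum_{l\geq cs/4+L}\alpha_1^l
$$
for some $\alpha_1<1$. So we can fix $L$ with two properties. The tempered words of each length have weight at least $1/2$, for both $\mu$ and $\mu'$. Those in $\CK_q\cap\Sigma_n$ have $\mu$-weight bounded away from zero, for large multiples $n$ of $p_q$.

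\emph{Step 2: concatenation.} Let $a,g,b$ be tempered words longer than a suitable constant. In the rest of the proof, $C$ and $A$ do not depend on $a,g,b$. Prefixes and suffixes $y$ of length $l$ of these words satisfy $\|y\|\geq2cl-C$.

Choose $f'\in\CF$ by Lemma \ref{lem-join} (i) for the suffix of $g$ and the prefix of $b$ of a large fixed length. By Lemma \ref{lem-stable} and \eqref{hyp}, part (ii) of that lemma applies to all longer suffixes and prefixes. Shorter ones cost only a constant. Hence each factor $y$ of $gf'b$ which meets $f'$ satisfies $\|y\|\geq2cl-C$, where $l$ is its length. In particular, all prefixes of $gf'b$ satisfy this bound. So we can choose $f\in\CF$ for $a$ and $gf'b$ in the same way.

Let $u$ be the path from $1$ traced by $afgf'b$. Call $|a|$ and $|a|+|g|$ the \emph{marked times}. We have shown that
\begin{equation}\label{marked}
\|u_j^{-1}u_{j'}\|\geq2c(j'-j)-C\qquad\text{if $[j,j']$ contains a marked time.}
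\end{equation}
By Lemma \ref{lem-track}, a geodesic with the endpoints of $u$ passes within a bounded distance of $a$. Likewise, a geodesic from $1$ to $gf'b$ passes within a bounded distance of $g$. Hence $u$ is $A$-geodesic for some $A$.

Let $s(j)$ be the distance from $j$ to the marked times. By \eqref{marked} and temperedness, every subpath of $u$ which contains the index $j$ and has length at least $cs(j)/4+C$ is $c$-fast. So by Lemma \ref{lem-track}, any $A$-geodesic path $v$ with the same endpoints satisfies
\begin{equation}\label{sublinear}
d_S(u_j,v_j)\leq cs(j)/2+C.
\end{equation}

\emph{Step 3: two representations of one element.} Fix $g$. Consider the pairs $(a,b)$ as above with $a\in\CK_q$ and $|a|+|b|=k$. By Step 1, the sum of $\mu(a)\mu(b)$ over them grows linearly with $k$. The products $afgf'b$ lie in a ball of radius $k+|g|+C$. By Proposition \ref{pro-pure}, some element has at least $c_gk$ such representations, where $c_g>0$ does not depend on $k$.

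A representation of this element is determined by $a,f,f'$, and $a$ lies within a bounded distance of a fixed geodesic from $1$. So boundedly many representations share a value of $|a|$. For large $k$ there are therefore two of them, coming from $(a,b)$ and $(a',b')$, with $|a'|\geq|a|+|g|$. Let $u$ and $v$ be their paths, and put
$$
y=a'\big[\,|a|,\,|a|+|g|\,\big].
$$
This normal word has length $|g|$, and \eqref{sublinear} at the marked times gives
\begin{equation}\label{near}
g\in B_C\,y\,B_C.
\end{equation}
Moreover, if $[j,j']\subset[0,|a'|]$ contains a marked time, then $s(j)+s(j')\leq j'-j$. So \eqref{marked} and \eqref{sublinear} give
\begin{equation}\label{margin}
\|a'[j,j']\|\geq\tfrac32c(j'-j)-C.
\end{equation}

Let $\hat a$ be the word glued from the pieces of the closed walk $a'$. It is $a'$ with $m$ extra letters at each end. There is a constant $L'$ such that every regeneration point of $y$ at distance at least $L'$ from both ends of $y$ is a regeneration point of $\hat a$. Indeed, $|a|$ is a multiple of $m$, and (R2) is unchanged. Condition (R1) for factors that leave $y$ follows from \eqref{margin}, since the extra letters only alter the constant.

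\emph{Step 4: counting.} Either $y$ has boundedly many regeneration points, or we can cut it at the first and the last of the points just described. In the second case $y=y_1y_2y_3$, where $y_2$ labels a walk in the irreducible component of $q$. By locality, $y_1$ and $y_3$, each extended by the $m$ adjacent letters of $y$, are normal words with boundedly many regeneration points.

The series of the walks in the component of $q$ converges for $0<z<e^{-P_q(\tau)}$. By Lemma \ref{lem-tail}, so does the series of all the words $y$ that arise. By \eqref{near}, the map $g\mapsto y$ is boundedly many-to-one and changes $\pi$ by a bounded amount. It preserves length. So the series of the tempered words converges for these $z$ too. By Step 1, its radius of convergence is $e^{-P(\tau)}$. Hence $P(\tau)\leq P_q(\tau)$.
\end{proof}

\begin{theorem}\label{thm-pressure}
The function $P$ is real-analytic on $\R^d$, and its Hessian is positive definite. Each $t\in\R^d$ has a complex neighbourhood on which, uniformly,
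\begin{equation}\label{main}
Z_n(\tau)=c_n(\tau)e^{nP(\tau)}+O(\theta^n).
\end{equation}
Here $\theta<e^{P(t)}$, the function $c_n$ is holomorphic in $\tau$ and periodic in $n$, and $c_n(\tau)\geq1$ for real $\tau$.
\end{theorem}

\begin{proof}
The point $t$ was arbitrary. So analyticity and \eqref{main} follow from \eqref{branches} and Proposition \ref{pro-equal}. The bound on $c_n$ follows from $Z_n(\tau)\geq e^{nP(\tau)}$.

Fix $q\in\Theta$. The weight $\mu$ is a probability on the first returns $y$ to $q$. Differentiating the identity $F_q(e^{-P(\tau)},\tau)=1$ twice at $t$ in a direction $\xi\neq0$, we get
$$
\langle\xi,\nabla^2P(t)\xi\rangle\sum_y\mu(y)|y|
=\sum_y\mu(y)\big\langle\xi,\pi(y)-|y|\nabla P(t)\big\rangle^2.
$$
Suppose that the right side vanishes. The same identity then shows that $s\mapsto P(t+s\xi)$ is affine near $0$, hence on $\R$ by analyticity. On the other hand, since $a^n\in B_n$ for $a\in S$,
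\begin{equation}\label{support}
\max_{x\in\Pi}\langle\tau,x\rangle\leq P(\tau)\leq\max_{x\in\Pi}\langle\tau,x\rangle+\log\#S\qquad(\tau\in\R^d).
\end{equation}
As $0$ is an interior point of $\Pi$, the function $P$ tends to $+\infty$ at both ends of every line. This is a contradiction.
\end{proof}

\section{\textbf{Proofs of the main theorems}}

\noindent\textbf{Proof of Theorem \ref{thm-sphere}.}
Part (i) is \eqref{main} at $\tau=t=0$; the preceding sections allow $d=0$. Since $P$ is even, $\nabla P(0)=0$. So \eqref{main} gives, for $\xi\in\R^d$,
$$
\frac{Z_n(i\xi/\sqrt n)}{Z_n(0)}\longrightarrow\exp\Big(-\frac12\langle\xi,\nabla^2P(0)\xi\rangle\Big).
$$
Part (ii) follows from L\'evy's continuity theorem. $\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{thm-direction}.}
By \eqref{support} and Theorem \ref{thm-pressure}, $\nabla P$ is an analytic diffeomorphism from $\R^d$ onto the interior of $\Pi$. Define
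$$
\gamma(x)=\min_{t\in\R^d}\big(P(t)-\langle t,x\rangle\big).
$$
This function is real-analytic, its Hessian at $\nabla P(t)$ is $-(\nabla^2P(t))^{-1}$, and $\gamma(0)=P(0)=\log\omega$.

Let $t$ range over a compact set, and define a probability on $\Z^d$ by
$$
\nu_{n,t}(y)=\frac{e^{\langle t,y\rangle}}{Z_n(t)}\,\#\{g\in\Sigma_n:\pi(g)=y\}.
$$
Finitely many neighbourhoods from Theorem \ref{thm-pressure} cover the compact set, so all estimates below are uniform in $t$. We have $Z_n(t)\asymp e^{nP(t)}$, and there is $\varepsilon>0$ such that
\begin{equation}\label{gauss}
|Z_n(t+i\xi)|\leq CZ_n(t)e^{-\varepsilon n|\xi|^2}\qquad(|\xi|\leq\varepsilon).
\end{equation}
Let $\phi$ be the convolution square of a non-zero, smooth, even, non-negative function supported in $|\xi|\leq\varepsilon/2$. Put $\psi(y)=\int\phi(\xi)e^{i\langle\xi,y\rangle}d\xi$. Then $\psi$ is non-negative and summable on $\Z^d$, both $\phi(0)$ and $\psi(0)$ are positive, and
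\begin{equation}\label{fourier}
\sum_y\nu_{n,t}(y)\psi(y-x)=\int\phi(\xi)e^{-i\langle\xi,x\rangle}\frac{Z_n(t+i\xi)}{Z_n(t)}\,d\xi.
\end{equation}

\textbf{Upper bound.} By \eqref{gauss} and \eqref{fourier},
\begin{equation}\label{atom}
\nu_{n,t}(x)\leq C(n+1)^{-d/2}\qquad\text{for all }n\geq0,\ x\in\Z^d.
\end{equation}
Choose $t$ with $\nabla P(t)=x/n$ and sum over spheres. Since $P(t)\geq\log\omega>0$,
$$
N_n(x)\leq Ce^{-\langle t,x\rangle}\sum_{j=0}^n(j+1)^{-d/2}e^{jP(t)}\leq C'n^{-d/2}e^{n\gamma(x/n)}.
$$

\textbf{Lower bound.} Let $x/n$ range over a compact neighbourhood $\Omega'$ of $\Omega$ in the interior of $\Pi$, and again let $\nabla P(t)=x/n$. Rescale $\xi$ by $\sqrt n$ in \eqref{fourier}. By \eqref{main}, Taylor's formula and the bound \eqref{gauss}, the integral equals
$$
(1+o(1))\,\phi(0)\,n^{-d/2}\int_{\R^d}e^{-\frac12\langle\xi,\nabla^2P(t)\xi\rangle}d\xi.
$$
By \eqref{atom} and the summability of $\psi$, there is a fixed $R$ such that the terms with $|y-x|\leq R$ give at least half of the sum in \eqref{fourier}. So for some such $y$,
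$$
N_n(y)\geq c'n^{-d/2}e^{n\gamma(x/n)},
$$
with a constant $c'>0$. Choose $k$ such that $\pi(B_k)$ contains every integer vector of norm at most $R$. Then $N_{n+k}(x)\geq N_n(y)$. Finally, replace $n$ by $n-k$. For $x\in n\Omega$ and large $n$, we have $x/(n-k)\in\Omega'$ and $(n-k)\gamma(x/(n-k))=n\gamma(x/n)+O(1)$. The lower bound follows. $\Box$

\medskip

\noindent\textbf{Proof of Theorem \ref{thm-kernel}.}
Let $\pi$ be the map from $G$ onto $G/H$ modulo its torsion. Then $H$ has finite index in $\ker\pi$. So there are constants $k$ and $C$ with
$$
N_{n-k}(0)/C\leq\#(H\cap B_n)\leq N_n(0),
$$
and the estimate follows from Theorem \ref{thm-direction}.

If $\sum_{g\in H}z^{|g|}$ were rational, then $\sum_n\#(H\cap B_n)z^n$ would be rational with radius of convergence $1/\omega$. It would have a pole on the circle $|z|=1/\omega$. This is impossible, because $\omega^{-n}\#(H\cap B_n)$ tends to $0$. $\Box$

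\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman, {\it Tree graph inequalities and critical behavior in percolation models}, J. Statist. Phys. \textbf{36} (1984).

\bibitem{CF} D. Calegari and K. Fujiwara, {\it Combable functions, quasimorphisms, and the central limit theorem}, Ergodic Theory Dynam. Systems \textbf{30} (2010).

\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik, {\it Fluctuation theory of connectivities for subcritical random cluster models}, Ann. Probab. \textbf{36} (2008).

\bibitem{Ca} J. W. Cannon, {\it The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata \textbf{16} (1984).

\bibitem{CS} S. Cantrell and R. Sharp, {\it Relative growth in hyperbolic groups}, Monatsh. Math. \textbf{195} (2021).

\bibitem{Ch} I. Choi, {\it Acylindrically hyperbolic groups and counting problems}, Preprint 2025.

\bibitem{Ep} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, {\it Word Processing in Groups}, Jones and Bartlett, Boston, 1992.

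\bibitem{Fu} K. Fujiwara, {\it The rates of growth in an acylindrically hyperbolic group}, Preprint 2021.

\bibitem{FS} K. Fujiwara and Z. Sela, {\it The rates of growth in a hyperbolic group}, Invent. Math. \textbf{233} (2023).

\bibitem{GTT} I. Gekhtman, S. J. Taylor and G. Tiozzo, {\it Central limit theorems for counting measures in coarse negative curvature}, Compos. Math. \textbf{158} (2022).

\bibitem{Hu} T. Hutchcroft, {\it Self-avoiding walk on nonunimodular transitive graphs}, Ann. Probab. \textbf{47} (2019).

\bibitem{Ke} H. Kesten, {\it On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963).

\bibitem{Ma} M. F. Marashdeh, {\it A phase transition in the directional growth of lamplighter groups}, Preprint 2026 (arXiv:2607.21658).

\bibitem{MS} P. Mathieu and A. Sisto, {\it Deviation inequalities for random walks}, Duke Math. J. \textbf{169} (2020).

\bibitem{Os} D. Osin, {\it Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

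\bibitem{PS} M. Pollicott and R. Sharp, {\it Growth series for the commutator subgroup}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem{Ri} I. Rivin, {\it Growth in free groups (and other stories)---twelve years later}, Illinois J. Math. \textbf{54} (2010).

\bibitem{Sc} E. Schesler, {\it The relative exponential growth rate of subgroups of acylindrically hyperbolic groups}, J. Group Theory \textbf{25} (2022).

\bibitem{Sh} R. Sharp, {\it Local limit theorems for free groups}, Math. Ann. \textbf{321} (2001).

\bibitem{Ya} W. Y. Yang, {\it Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019).

\end{thebibliography}
\end{document}
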